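\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\im}{\operatorname{im}}

\title{Finiteness of Rank Two Attractors in Several Parameters}
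\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Zilber--Pink conjecture predicts that a family of Calabi--Yau threefolds has only finitely many rank two attractors outside finitely many subvarieties of Shimura type. We prove this for absolute attractors, with any number of parameters, provided that the holomorphic form acquires a logarithmic period along every degeneration. The Hodge conjecture implies that every rank two attractor is absolute. We verify the condition on degenerations for the five-parameter Hulek--Verrill family and for three-parameter families of fiber products. In an arbitrary family, we obtain the same conclusion for absolute attractors with good reduction outside a fixed finite set of primes, with no restriction on their degree.

The main step bounds the discriminant of an attractor by a power of its degree. It uses only the splitting of the Galois representations, and it also shows that these splittings occur at finitely many points of bounded degree. The bound comes from a $p$-adic rigidity theorem that requires no ordinarity, together with the recently proved zero-free half-plane for Dedekind zeta functions.
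\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Calabi--Yau threefold will be smooth and projective, with trivial canonical bundle and $H^1(X,\cO_X)=0$.

\subsection{Rank two attractors and a finiteness question}

Let $F\subset\C$ be a number field, and let $S$ be a smooth, geometrically connected, quasi-projective $F$-variety of dimension $h\geq1$. By a \emph{family} we mean a smooth projective morphism $\mathscr X\to S$ with Calabi--Yau threefolds as fibers, whose Kodaira--Spencer map is injective at every point.

A point $t\in S(\C)$ is a rank two attractor, or simply an \emph{attractor}, if $H^{3,0}(X_t)\oplus H^{0,3}(X_t)$ is the complexification of a plane $A_t\subset H^3(X_t,\Q)$ \cite{Moore}. Let $e_t$ be the orthogonal projector onto $A_t$. The \emph{discriminant} $D(t)$ is the least positive integer such that $D(t)e_t$ preserves $H^3(X_t,\Z)/\mathrm{tors}$. Equivalently, it is the intersection number of two generators of the charge lattice, up to sign. We say that $t$ has complex multiplication if the Hodge structure $A_t$ does.

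Attractors are isolated, but there can be infinitely many. We call an irreducible closed subvariety $Z\subset S_\C$ of positive dimension \emph{of Shimura type} if the following holds. On a finite \'etale cover of the smooth locus of $Z$, the line $H^{3,0}$ lies in a rational subvariation whose period map is a dominant morphism to a connected Shimura variety. Lam shows that the attractors of Hermitian symmetric variations are CM points \cite{Lam}. The Zilber--Pink conjecture of Baldi, Klingler, and Ullmo predicts that these subvarieties account for all but finitely many attractors; compare \cite[\S5.5]{BKU}. We study this prediction when $h$ is arbitrary.

\subsection{Main results}

We call an attractor \emph{absolute} if $e_t$ is an absolute Hodge cycle \cite{DeligneHodge} that is de Rham in the sense of Blasius \cite{Blasius}. The second condition says that the $p$-adic comparison isomorphisms match its \'etale and de Rham components. Both conditions hold if $e_t$ is algebraic or motivated \cite{Andre96}. Since there are only countably many attractors, an attractor with absolute Hodge projector belongs to $S(\overline\Q)$.

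Let $\Delta^*$ be a punctured disk. A \emph{degenerating arc} is a holomorphic map $\Delta^*\to S(\C)$ that extends to a compactification of $S$ and sends the origin to the boundary. Let $\Omega$ be a generator of $H^{3,0}$ along the arc. We call the arc \emph{logarithmic} if some period of $\Omega$ has infinitely many branches on $\Delta^*$. We call the family \emph{logarithmic} if all its degenerating arcs are logarithmic. Nodal degenerations and degenerations at infinite Weil--Petersson distance are logarithmic.

Our main theorem is the following.

\begin{theorem}\label{thm:main}
In a logarithmic family, the Zariski closure of any set of absolute attractors is a finite union of points and subvarieties of Shimura type. All but finitely many absolute attractors have complex multiplication.
\end{theorem}

The arithmetic part of the proof does not use Betti cohomology. We call $t\in S(\overline\Q)$ a \emph{Galois attractor} if, for every prime $\ell$, there is an idempotent $e_\ell$ of $H^3(X_t,\Q_\ell)$ with two properties. It commutes with an open subgroup of the Galois group, and at every place above $\ell$ its image is a plane with Hodge--Tate weights $0$ and $3$. Absolute attractors are Galois attractors. So are fibers over $\Q$ whose cohomology has the representations of a weight four newform as direct summands.

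Fix a model of the family over $\cO_F[1/N_0]$. A prime $p\nmid N_0$ is \emph{bad} for $t\in S(\overline\Q)$ if $t$ fails to be integral at some place above $p$. Let
\[
d(t)=[F(t):\Q],\qquad n(t)=\sum_{p\text{ bad for }t}\log p .
\]

\begin{theorem}\label{thm:bound}
For every family there are constants $C,c>0$ with the following properties.
\begin{enumerate}
\item Every Galois attractor satisfies $D(t)\leq C\bigl(d(t)+n(t)\bigr)^c$.
\item For $x\geq1$, at most $Cx^c$ Galois attractors satisfy $d(t)+n(t)\leq x$.
\item If the family is logarithmic, every Galois attractor satisfies $n(t)\leq C\,d(t)$.
\end{enumerate}
\end{theorem}

The discriminant of a Galois attractor is defined in Section~\ref{sec:prelim}. By (2) and (3), a logarithmic family has only finitely many Galois attractors of bounded degree. This statement involves no assumption on Hodge cycles.

For families that are not logarithmic, we have the following result.

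\begin{theorem}\label{thm:integral}
Let $\mathscr X\to S$ be any family. Let $\mathcal A$ be a set of absolute attractors on which $n(t)$ is bounded by a polynomial in $d(t)$. Then the Zariski closure of $\mathcal A$ is a finite union of points and subvarieties of Shimura type, and all but finitely many points of $\mathcal A$ have complex multiplication.
\end{theorem}

For example, $\mathcal A$ can consist of all absolute attractors that are integral outside a fixed finite set of primes.

We give two applications. The first is the full Hulek--Verrill family \cite{HV,CKM}, which compactifies
\begin{equation}\label{eq:HV}
X_0+\cdots+X_5=0,\qquad \frac{a_0}{X_0}+\cdots+\frac{a_5}{X_5}=0 .
\end{equation}
It has five parameters. The line $a=(1:t:\cdots:t)$ gives the covering family of the $A_4$ pencil studied in \cite{CEvS,Dummigan,Fu}. The second is the family of smooth fiber products of two fixed semistable rational elliptic surfaces, parametrized by an open subset of $\mathrm{PGL}_2$.

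\begin{theorem}\label{thm:examples}
These families are logarithmic, and their bases are not of Shimura type. In each of them, the absolute attractors are not Zariski dense, and only finitely many of them lack complex multiplication. Each has only finitely many Galois attractors of bounded degree.
\end{theorem}

\subsection{Earlier work and the method}

Candelas, de la Ossa, Elmi, and van Straten found three candidate attractors in the $A_4$ pencil and asked whether there are others \cite{CEvS}. Splittings at individual parameters are proved by Chen and Scheidegger \cite{CS}, Xiao and Wu \cite{XW}, and Gaiur, Golyshev, Kerr, and Pichon-Pharabod \cite{GGKP}. Xiao and Wu also show that $-1/7$ is the only smooth rational parameter of that pencil with reducible $31$-adic cohomology. The finiteness theorems of \cite{BKU} concern Hodge loci of positive dimension. Recent results on isolated points, such as \cite{OpenAIZP,Papas}, treat curves in Shimura varieties. We know of no earlier finiteness theorem for non-CM attractors of unbounded degree in a family with several parameters.

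Our starting point is the paper of Fu \cite{Fu}. Under ordinarity hypotheses, she shows that a rank two splitting determines the position of the parameter in its residue disk. She also controls the denominator of the projector at $t=-1/7$ by writing it as a polynomial in the Frobenius at $3$. We make both observations uniform and use each to improve the other.

First, let $p$ be large compared with $d(t)$ and prime to $D(t)$. Then the gap between the weights $0$ and $3$ persists modulo $p$. At a place of good reduction this makes $t$ rigid, hence unramified. In a logarithmic family it also excludes bad reduction. Thus $d(t)$ and $D(t)$ control the ramification of the Galois representations.

Next, effective Chebotarev gives a Frobenius element that separates the two summands and has norm polynomial in $d(t)$ and $\log D(t)$. Its characteristic polynomial bounds $D(t)$. No bound for the height of $t$ is needed, which is why the base can have any dimension. We finish with the strategy of Pila and Zannier \cite{PZ}.

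The use of small primes for special points goes back to Edixhoven \cite{Edixhoven}. The unramifiedness statement is modeled on Coleman's theorem on torsion points \cite{Coleman}, and the use of $p$-adic period maps follows Lawrence and Venkatesh \cite{LV}.

The only input from 2026 that we need beyond \cite{Fu} is the zero-free half-plane for Dedekind zeta functions. It is proved in the preprints \cite{CT,Liu}, which build on \cite{OpenAIQRH}. It enters only through Lemma~\ref{lem:chebotarev}, which also follows from the generalized Riemann hypothesis.

\section{Preliminaries}\label{sec:prelim}

We fix integral models and record the two main external inputs.

\subsection{Conventions}

Let $V$ be the local system $H^3(X_t,\Z)/\mathrm{tors}$, of rank $b$. Let $(H,\nabla,\Fil)$ be the corresponding de Rham bundle, and let $\Omega$ denote a local generator of $\Fil^3$. The letters $C,c$ denote positive constants that depend only on the family and may change from line to line.

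Our theorems are unaffected by enlarging $F$ or $N_0$, or by replacing $S$ with a connected finite \'etale cover. These operations change $d(t)$ by a bounded factor and $n(t)$ by a bounded amount. We may therefore assume the following.
\begin{itemize}
\item The \'etale sheaf $V/3V$ is constant on $S$. In particular, the local monodromy at infinity is unipotent.
\item The integer $N_0$ is divisible by $6$ and by the discriminant of $F$.
\item The model of $S$ is smooth, and the family over it is smooth and projective. Its Hodge cohomology is locally free, and the Hodge--de Rham spectral sequence degenerates.
\item The map $T_S\to\operatorname{Hom}(\Fil^3,\gr^2)$ induced by $\nabla$ is injective at every point of the model.
\end{itemize}

We normalize $p$-adic valuations by $v(p)=1$. For a finite extension $L/\Q_p$, we write $e_L$ for its ramification index, $W$ for the Witt vectors of its residue field, and $L_0=W[1/p]$. Hodge--Tate weights are normalized to agree with Hodge degrees.

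\subsection{Galois attractors}

Let $t$ be a Galois attractor. Over $\C_\ell$, the idempotent $e_\ell$ is the sum of the Hodge--Tate projectors of weights $0$ and $3$. It is therefore unique, and it commutes with the full Galois group of $F(t)$. Let $\ell^{m_\ell}$ be its denominator on $V_t\otimes\Z_\ell$, and let $D(t)=\prod_\ell\ell^{m_\ell}$. Lemma~\ref{lem:separate} will show that this product is finite.

For an absolute attractor, $e_\ell=e_t\otimes1$, so the two definitions of $D(t)$ agree. Moreover, every conjugate of an absolute attractor over $F$ is an attractor with the same discriminant. Indeed, the conjugate of $e_t$ is a rational idempotent, it acts in the same way on the Hodge graded pieces, and it has the same $\ell$-adic denominators.

\subsection{The Hodge gap modulo \texorpdfstring{$p$}{p}}

\v Cesnavi\v cius and Koshikawa attach to each Galois-stable lattice in a de Rham representation a lattice in its de Rham module, functorially. Suppose that $Y/\cO_L$ is proper and semistable, and that its logarithmic de Rham cohomology is free in degrees $i$ and $i+1$. Then their functor sends $H^i(Y_{\overline L},\Z_p)$ to $H^i_{\log\mathrm{dR}}(Y/\cO_L)$ \cite[Theorem~8.7]{CK}. We use throughout that the different constructions of the $p$-adic period isomorphisms agree \cite{Niziol20,Gilles}.

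\begin{lemma}\label{lem:gap}
Let $t$ be a Galois attractor, let $p\nmid D(t)$, and embed $F(t)$ in a finite extension $L/\Q_p$. Let $Y/\cO_L$ be proper, log smooth, saturated, and vertical. Assume that its logarithmic Hodge cohomology is free and that its Hodge--de Rham spectral sequence degenerates. Suppose that there is a birational morphism $\beta:Y_L\to X_{t,L}$.

Then the de Rham realization $\varepsilon$ of $\beta^*e_p\beta_*$ preserves $H^3_{\log\mathrm{dR}}(Y/\cO_L)$. Its image contains $\Fil^3$. The reduction $\overline A$ of this image modulo the maximal ideal is a plane with
\begin{equation}\label{eq:gap}
\overline A\cap\Fil^1=\Fil^3 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\beta_*\beta^*=1$, the map $\beta^*e_p\beta_*$ is an integral Galois-equivariant idempotent. Its image has weights $0$ and $3$. After a finite extension of $L$, a logarithmic blow-up of $Y$ is semistable \cite{Saito}. Such a blow-up does not change logarithmic Hodge or de Rham cohomology \cite[Theorem~11.3]{KatoToric}. Functoriality of the lattice above shows that $\varepsilon$ is integral.

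The number $h^{3,0}$ is a birational invariant, so $\Fil^3$ and $\gr^0$ are free of rank one. The idempotent $\varepsilon$ acts as the identity on both. Hence $\overline A$ contains $\Fil^3$ and surjects onto $\gr^0$, which gives \eqref{eq:gap}.
\end{proof}

\subsection{Small Frobenius elements}

There is an absolute constant $\delta_0>0$ such that no Dedekind zeta function vanishes for $\operatorname{Re}s>1-\delta_0$ \cite[Theorem~1.1]{CT}; see also \cite{Liu}. Let $K'/K$ be a Galois extension of number fields with group $\Gamma$. For a conjugacy class $\mathcal C$, let $\pi_{\mathcal C}(x)$ count the unramified places of norm at most $x$ with Frobenius in $\mathcal C$. The method of Lagarias and Odlyzko \cite{LO} then gives, for $x\geq2$,
\begin{equation}\label{eq:chebotarev}
\pi_{\mathcal C}(x)-\frac{|\mathcal C|}{|\Gamma|}\operatorname{Li}(x)
\ll x^{1-\delta_0}(\log x)\bigl(\log|d_{K'}|+[K':\Q]\log x\bigr)
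\end{equation}
with an absolute implied constant; see \cite[Theorem~1.1]{FSW}.

\begin{lemma}\label{lem:chebotarev}
Suppose that $K'/\Q$ is unramified outside a finite set of primes $\cP$, and let $Q=[K':\Q]+\sum_{p\in\cP}\log p$. Every conjugacy class of $\Gamma$ contains the Frobenius at a place of $K$ that does not lie above $\cP$ and has norm at most $CQ^c$.
\end{lemma}

\begin{proof}
The usual bound for the different gives $\log|d_{K'}|\ll Q^3$ \cite[\S1]{Serre}. The main term of \eqref{eq:chebotarev} is at least $\operatorname{Li}(x)/Q$, and at most $2Q^2$ places lie above $\cP$. Take $x=CQ^c$ with $C$ and $c$ large.
\end{proof}

\section{Rigidity at places of good reduction}

This section shows that an attractor is determined in its residue disk by a plane in crystalline cohomology. We make no assumption on the Newton polygon.

Let $t$ be a Galois attractor, let $p\nmid N_0D(t)$, and let $L$ be the completion of $F(t)$ at a place above $p$. Assume that $t\in S(\cO_L)$ and that $e_L<p-1$. Let $y$ be the reduction of $t$ and let $M=H^3_{\mathrm{cris}}(X_y/W)$. The idempotent $e_p$ induces an idempotent $\varepsilon$ of $M[1/p]$. Write $A$ for its image.

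Choose local coordinates $x_1,\ldots,x_h$ at $y$ over $W$. Let $\mathcal B$ be the set of $\overline\Q_p$-points of the residue disk with $v(x_i)\geq1/e_L$ for every $i$. On $\mathcal B$ the Taylor isomorphism of the connection converges and is integral. It identifies the de Rham lattice of a fiber with the base change of $M$ \cite{BO}, and it sends $\Omega$ to
\[
\Omega(x)=\sum_\alpha c_\alpha\frac{x^\alpha}{\alpha!},\qquad c_\alpha=(\nabla^\alpha\Omega)(0)\in M .
\]

\begin{proposition}\label{prop:rigid}
The point $t$ is the only $s\in\mathcal B$ such that $\Omega(s)\in A\otimes\overline\Q_p$. The extension $L/\Q_p$ is unramified.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gap}, the idempotent $\varepsilon$ preserves $M$, we have $\Omega(t)\in A\otimes L$, and the reduction $\overline A$ satisfies \eqref{eq:gap}.

Suppose that $s\neq t$ is another such point. Write $x(s)-x(t)=\lambda\xi$, where $\xi$ is an integral vector with nonzero reduction. For $|\alpha|\geq2$,
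\[
v\left(\frac{x(s)^\alpha-x(t)^\alpha}{\lambda\,\alpha!}\right)
\geq(|\alpha|-1)\left(\frac1{e_L}-\frac1{p-1}\right)>0 .
\]
Hence $\lambda^{-1}(\Omega(s)-\Omega(t))$ is integral and reduces to $\nabla_\xi\Omega(y)$. This reduction lies in $\overline A\otimes\overline\F_p$. It lies in $\Fil^2$ by Griffiths transversality. It does not lie in $\Fil^3$, because the Kodaira--Spencer map at $y$ is injective. This contradicts \eqref{eq:gap}.

The plane $A$ and the series $\Omega(x)$ are defined over $L_0$, and $F\subset L_0$. By uniqueness, $t$ is fixed by the Galois group of $L_0$. Thus $L=L_0$.
\end{proof}

\section{A bound for the discriminant}

We now prove the first two parts of Theorem~\ref{thm:bound}. Fix a Galois attractor $t$ and let $K=F(t)$. Call a place $w\nmid N_0$ of $K$ \emph{good} if $t$ is integral at $w$.

At a good place, geometric Frobenius has a characteristic polynomial $P_w\in\Z[T]$ that is independent of $\ell$, for $w\nmid\ell$. Its roots have absolute value $(\mathrm Nw)^{3/2}$ \cite{DeligneWeil}. It is also the characteristic polynomial of the linearized crystalline Frobenius \cite{KM}. Let $r$ be the largest number of distinct roots of any $P_w$. For a matrix $g$, let
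\[
\delta(g)=\det\bigl(\operatorname{tr}g^{i+j}\bigr)_{0\leq i,j<r}.
\]
This vanishes if $g$ has fewer than $r$ distinct eigenvalues. If $g$ has exactly $r$ distinct eigenvalues $\alpha_i$, with multiplicities $\mu_i$, then
\[
\delta(g)=\prod_i\mu_i\prod_{i<j}(\alpha_i-\alpha_j)^2 .
\]
The number $\delta_w=\delta(\Frob_w)$ is an integer, and $|\delta_w|\leq C(\mathrm Nw)^c$.

\subsection{Separating the two summands}

\begin{lemma}\label{lem:separate}
Let $w\mid p$ be a good place with $\delta_w\neq0$. For $\ell\neq p$, the element $\Frob_w$ has no common eigenvalue on $\im e_\ell$ and $\ker e_\ell$, and $\delta_w^{2b}e_\ell$ is integral. The linearized crystalline Frobenius at $w$ has no common eigenvalue on $\im\varepsilon$ and $\ker\varepsilon$. In particular, $D(t)$ is finite.
\end{lemma}

\begin{proof}
For any prime $\ell$, let $G_\ell$ be the Zariski closure of the image of the Galois group of $K$ in $\mathrm{GL}(V_t\otimes\Q_\ell)$.

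Since $V/3V$ is constant, the roots of $P_{w'}$ are congruent to $1$ modulo $3$ for every good place $w'$. They generate a torsion free group, so the Zariski closure of the group generated by $\Frob_{w'}$ is connected. By Chebotarev density, $G_\ell$ is connected, and each of its elements has at most $r$ distinct eigenvalues. A maximal torus therefore has at most $r$ distinct weights.

Let $g\in G_\ell(\overline\Q_\ell)$ have $r$ distinct eigenvalues. Choose a maximal torus containing its semisimple part. Distinct weights then take distinct values on that element. The torus contains a conjugate of a Hodge--Tate cocharacter, whose weights are $0,3$ on $\im e_\ell$ and $1,2$ on $\ker e_\ell$. Thus no weight of the torus occurs on both summands, and neither does any eigenvalue of $g$.

This applies to $\Frob_w$ when $\ell\neq p$. It also applies to the linearized crystalline Frobenius. Indeed, that map is a tensor automorphism of $D_{\mathrm{cris}}$, and over $\overline\Q_p$ this fiber functor is isomorphic to the \'etale one.

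For $\ell\neq p$, write $P_w=P'P''$ in $\Z_\ell[T]$, where $P'$ belongs to $\im e_\ell$. Their resultant has the form $\rho=U'P'+U''P''$ with $U',U''\in\Z_\ell[T]$. Then $\rho e_\ell=(U''P'')(\Frob_w)$ is integral. The resultant is a product of $2(b-2)$ differences of distinct roots, each of which divides $\delta_w$. Hence $\rho$ divides $\delta_w^{2b}$.
\end{proof}

\subsection{A separating place of small norm}

Let $\cP$ be the set of primes that divide $N_0D(t)$, are bad for $t$, or are at most $d(t)+1$. By Proposition~\ref{prop:rigid}, the extension $K/\Q$ is unramified outside $\cP$. Let
\[
Q(t)=d(t)+n(t)+\log D(t),
\]
so that $\sum_{p\in\cP}\log p\leq CQ(t)$. The next proof uses Faltings's argument for finiteness of Galois representations \cite{Faltings}.

\begin{lemma}\label{lem:small}
There are places $w_1,w_2$ of $K$ above distinct primes outside $\cP$ such that $\delta_{w_i}\neq0$ and $\mathrm Nw_i\leq CQ(t)^c$.
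\end{lemma}

\begin{proof}
The polynomial $\delta$ is homogeneous of degree $k=r(r-1)$, so $\delta(g)$ is a linear function of $g^{\otimes k}$. Let $\Lambda$ be the $\Z_3$-algebra spanned by the image of the Galois group in $\End\bigl((V_t\otimes\Z_3)^{\otimes k}\bigr)$. Its rank is bounded in terms of $b$. By the definition of $r$, the linear function above is nonzero on $\Lambda$.

Let $\Gamma$ be the image of the Galois group in $(\Lambda/3\Lambda)^\times$, and let $K'/K$ be the corresponding extension. Then $[K':\Q]\leq Cd(t)$, and $K'/\Q$ is unramified outside $\cP$. Use Lemma~\ref{lem:chebotarev} to choose a small Frobenius element in every class of $\Gamma$. These elements and their conjugates span $\Lambda/3\Lambda$, and hence span $\Lambda$ by Nakayama's lemma. Since $\delta$ is invariant under conjugation, it is nonzero on one of the chosen elements. This gives $w_1$. Adding its residue characteristic to $\cP$ and repeating the argument gives $w_2$.
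\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}(1) and (2)]
By Lemma~\ref{lem:separate}, $D(t)$ divides $(\delta_{w_1}\delta_{w_2})^{2b}$. Therefore
\[
D(t)\leq C\bigl(d(t)+n(t)+\log D(t)\bigr)^c .
\]
Since $(\log D)^c=o(D)$, this proves (1).

Suppose that $d(t)+n(t)\leq x$. By (1), the norm $q$ of $w_1$ is at most $Cx^c$. Let $y\in S(\F_q)$ be the reduction of $t$ at $w_1$. By Lemma~\ref{lem:separate}, the plane $A\subset H^3_{\mathrm{cris}}(X_y/W)[1/p]$ is, after extension of scalars, a sum of at most two generalized eigenspaces of the linearized Frobenius. There are at most $b^2$ such planes. By Proposition~\ref{prop:rigid}, the triple $(q,y,A)$ determines a point of $S(W)$, and hence determines $t$ up to conjugation. The number of these triples is bounded by a polynomial in $x$, and $t$ has at most $x$ conjugates. This proves (2).
\end{proof}

\section{Places of bad reduction}

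In this section the family is logarithmic. We prove the following proposition and deduce the last part of Theorem~\ref{thm:bound}.

\begin{proposition}\label{prop:bad}
If $p$ is bad for a Galois attractor $t$, then $p\mid D(t)$ or $p\leq Cd(t)$.
\end{proposition}

We first show that local monodromy does not kill $\Omega$ at a $p$-adic point near the boundary. We then show that an integral splitting would force it to do so.

\subsection{Monodromy near the boundary}

Choose a smooth projective compactification $\overline S$ with simple normal crossings boundary. Extend $H$ to Deligne's bundle with nilpotent residues, with its Hodge subbundles. After enlarging $F$ and $N_0$, these objects are defined over $\cO_F[1/N_0]$. Cover the model of $\overline S$ by finitely many affine charts on which $H$ and $\Fil^3$ are free. We choose each chart with \'etale coordinates $x_1,\ldots,x_h$ such that the boundary is $x_1\cdots x_k=0$.

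For $i\leq k$, let $N_i$ be the residue along $x_i=0$. Over $F$, it extends uniquely to a horizontal endomorphism $\cN_i$ of the $x_i$-adic completion of $H$. Over $\C$, this series converges, and $\exp(-2\pi\sqrt{-1}\,\cN_i)$ is the local monodromy.

We need a bound for its denominators. Let $\nabla_i$ be the action of $x_i\partial/\partial x_i$ on $\End H$. Lift $N_i$ to an integral section $\widetilde N_i$ of $\End H$, and let
\[
\cN_i^{(m)}=\prod_{j=1}^m\left(1-\frac{\nabla_i}{j}\right)^7\widetilde N_i .
\]
On the $j$th graded piece of the $x_i$-adic filtration, $\nabla_i$ acts as $j+\operatorname{ad}N_i$. Since $N_i^4=0$, we have $(\operatorname{ad}N_i)^7=0$. Thus the $j$th factor kills that graded piece, and it fixes $\cN_i$. It follows that $\cN_i^{(m)}\equiv\cN_i\pmod{x_i^{m+1}}$ and
\[
\cN_i^{(m)}-\cN_i^{(m-1)}\in(m!)^{-7}x_i^m\End H .
\]

Let $t\in S(L)$ extend to an $\cO_L$-point of the chart, and let $I(t)$ be the set of $i\leq k$ with $v(x_i(t))>0$. Suppose that $p>14e_L+1$. For $i\in I(t)$, the values $\cN_i^{(m)}(t)$ then converge to an endomorphism $\cN_i(t)$, and
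\begin{equation}\label{eq:tail}
v\bigl(\cN_i(t)-\cN_i^{(m)}(t)\bigr)\geq\frac{m+1}2\,v(x_i(t)).
\end{equation}

\begin{lemma}\label{lem:visible}
There is a constant $C_1$ with the following property. If $p>C_1e_L$ and $t\in S(L)$ has $I(t)\neq\varnothing$, then $\cN_i(t)\Omega(t)\neq0$ for some $i\in I(t)$.
\end{lemma}

\begin{proof}
Suppose otherwise. There is then a sequence of counterexamples $t_j\in S(L_j)$ in one chart, with $p_j/e_{L_j}\to\infty$. Let $\gamma_j=\max_{i\leq k}v(x_i(t_j))$. After passing to a subsequence, each ratio $v(x_i(t_j))/\gamma_j$ has a limit $\lambda_i$. Let $I=\{i\leq k:\lambda_i>0\}$. This set is nonempty and is contained in $I(t_j)$ for large $j$. Let $x_I=\prod_{i\in I}x_i$, and let $x'$ be the product of the other boundary coordinates.

Let $R$ be the coordinate ring of the chart over $F$. Let $\mathfrak a=(x_i:i\in I)$, and let $\widehat R$ be the $\mathfrak a$-adic completion of $R[1/x']$. Let $J\subset\widehat R$ be the ideal generated by the coordinates of the vectors $\cN_i\Omega$ for $i\in I$.

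Consider a complex point $y$ at which $\mathfrak a$ vanishes and $x'$ does not. We claim that the analytic germ of the zero set of $J$ at $y$ lies in $x_I=0$. If not, it contains a degenerating arc through $y$. The monodromy of this arc is a product of powers of the operators $\exp(-2\pi\sqrt{-1}\,\cN_i)$ with $i\in I$, so it fixes $\Omega$. All periods of $\Omega$ are then single valued, contrary to our hypothesis.

By the analytic Nullstellensatz and faithful flatness of completion, $x_I$ is nilpotent in $\widehat R/J$ at every maximal ideal. Since $\widehat R$ is noetherian, $x_I^\mu\in J$ for some $\mu$. For every $m$, we can therefore find $s$ such that
\[
x_I^\mu(x')^s\in\bigl(\text{coordinates of }\cN_i^{(m)}\Omega,\ i\in I\bigr)+\mathfrak a^{m+1}\quad\text{in }R.
\]
Fix $m$ and an identity expressing this membership. It is $p_j$-integral for large $j$. Evaluate it at $t_j$, using \eqref{eq:tail} and $\cN_i(t_j)\Omega(t_j)=0$. Dividing valuations by $\gamma_j$ and passing to the limit gives
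\[
\mu\sum_{i\in I}\lambda_i\geq\frac{m+1}2\min_{i\in I}\lambda_i .
\]
Here $\mu$ is independent of $m$, so this is false for large $m$.
\end{proof}

\subsection{Weakly semistable models}

To use $p$-adic Hodge theory at the boundary, we apply weak semistable reduction \cite[Theorem~0.3]{AK} and noetherian induction on $S$. We obtain finitely many collections of the following data.
\begin{itemize}
\item A smooth projective variety $S'$ with a normal crossings divisor, and a morphism $\psi:S'\to\overline S$.
\item A proper, log smooth, saturated, and vertical morphism $Y\to S'$.
\item A dense open subset $U\subset\psi^{-1}(S)$, disjoint from the divisor, and a morphism $Y|_U\to\mathscr X\times_SU$ that is birational on every fiber.
\end{itemize}
Every point of $S(\overline\Q)$ lifts to one of the sets $U$ after a field extension of bounded degree. The preimage of the boundary of $\overline S$ lies in the divisor of $S'$, since degenerating arcs have infinite monodromy.

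Let $H'$ be the third logarithmic de Rham cohomology of $Y/S'$. By \cite[\S7]{IKN}, the logarithmic Hodge cohomology is locally free and its spectral sequence degenerates. Moreover, $H'$ is Deligne's extension with nilpotent residues. In particular, $\psi^*H$ is a direct summand of $H'$ as a logarithmic connection.

Along a stratum of $S'$, all positive combinations of the residues have the same weight filtration $\mathrm W_\bullet$, which we center at $3$ \cite{CaK}. With $\Fil$ it defines the limit mixed Hodge structure. A nonzero vector of $\Fil^3$ has weight at least $3$, so
\begin{equation}\label{eq:weight}
\Fil^3\longrightarrow H'/\mathrm W_2\quad\text{is injective at every point of the stratum.}
\end{equation}
We enlarge $F$ and $N_0$ so that all these data and properties extend over $\cO_F[1/N_0]$. In particular, $\mathrm W_2$ is a subbundle on the model of each stratum, and \eqref{eq:weight} holds there.

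\subsection{Proof of the proposition}

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
Suppose that $p\nmid D(t)$ is bad for $t$ and that $p>Cd(t)$ with $C$ large. Choose a place at which $t$ specializes to the boundary. Lift $t$ to $t'\in U(L)$, where $L$ has bounded degree over the completion of $F(t)$. We may assume that $p>14e_L+1$ and $p>C_1e_L$.

Let $\pi$ be a uniformizer of $L$. Lift $t'\in S'(\cO_L)$ to a point $\tau\in S'(W[[u]])$ with $\tau(\pi)=t'$. We choose $\tau$ so that each boundary coordinate becomes a unit times a power of $u$. In a basis of $\tau^*H'$, the connection is $u\,d/du+G(u)$ with $G$ integral. Let $M$ be the fiber at $u=0$, and let $N=G(0)$.

There is a unique matrix $P(u)=\sum P_mu^m$ over $L_0$ with $P_0=1$ and $uP'+GP=PN$. Its coefficients satisfy
\[
(m+\operatorname{ad}N)P_m=-\sum_{j\geq1}G_jP_{m-j},
\]
so $v(P_m)\geq-7v(m!)$. Hence $P(\pi)$ is an isomorphism $M\otimes_W\cO_L\to H'_{t'}$ that reduces to the identity.

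The family $\tau^*Y$ is a log smooth lifting. Thus $M$ is the Hyodo--Kato cohomology of the special fiber, $N$ is its monodromy operator up to sign, and $P(\pi)$ is the Hyodo--Kato isomorphism \cite{HK}. The special fiber is of Cartier type because $Y\to S'$ is saturated. The semistable comparison theorem therefore applies \cite{Niziol08}.

The idempotent of Lemma~\ref{lem:gap} thus comes from an idempotent $\varepsilon$ of $M[1/p]$ commuting with $N$ and with the Frobenius $\varphi$. By that lemma and the integrality of $P(\pi)$, it preserves $M$. Let $A=\varepsilon M$. Its reduction satisfies \eqref{eq:gap}.

The kernel of $\varepsilon$ has Hodge degrees $1$ and $2$, so its Newton slopes lie in $[1,2]$. Since $N$ lowers slopes by one and $A$ has rank two, we have $N^2=0$. Consequently $\mathrm W_2=\im N$ and $\mathrm W_3=\ker N$ on $M[1/p]$.

We claim that $NA=0$. Otherwise, let $z$ generate the saturation of $NA$ in $A$. The two slopes of $A$ differ by one and have sum $3$. The line $Wz$ is therefore $\varphi$-stable of slope $1$, and $\varphi(z)\in pM$.

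The kernel of $\varphi$ on $M/pM$ is $\Fil^1$. Indeed, $\varphi$ modulo $p$ factors through $\gr^0=H^3(\cO)$. The logarithmic Cartier isomorphism \cite[Theorem~4.12]{KatoLog} identifies the second map of this factorization with the edge map of the conjugate spectral sequence. That sequence degenerates by a dimension count, so the edge map is injective.

Thus the nonzero vector $\bar z$ lies in $\overline A\cap\Fil^1=\Fil^3$. But $z\in\mathrm W_2$, which contradicts \eqref{eq:weight}. This proves the claim.

Since $\Omega(t)\in P(\pi)(A\otimes L)$, the vector $P(\pi)^{-1}\Omega(t)$ is killed by $N$. We now restrict to the summand $\psi^*H$. There $N=\sum_{i\in I(t)}a_iN_i$, where $a_i=\operatorname{ord}_\pi x_i(t)>0$. By \cite{CaK}, every positive combination of these $N_i$ has square zero and kernel $\mathrm W_3$. Hence every $N_i$ with $i\in I(t)$ kills $P(\pi)^{-1}\Omega(t)$.

The endomorphism $P(u)N_iP(u)^{-1}$ and the pullback of $\cN_i$ are horizontal and agree at $u=0$. They are therefore equal. Evaluating at $\pi$ gives $\cN_i(t)\Omega(t)=0$ for every $i\in I(t)$. This contradicts Lemma~\ref{lem:visible}.
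\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}(3)]
Proposition~\ref{prop:bad} gives $n(t)\leq Cd(t)+\log D(t)$. Part (1) gives $\log D(t)\leq C+c\log(d(t)+n(t))$. Hence $n(t)\leq Cd(t)$ after enlarging $C$.
\end{proof}

\section{Counting attractors}\label{sec:count}

This section is complex analytic. We bound the number of attractors of given discriminant and compare it with Theorem~\ref{thm:bound}.

Let $Z\subset S_\C$ be an irreducible closed subvariety of positive dimension whose smooth locus $Z^{\mathrm{sm}}$ contains an attractor. We trivialize $V$ on the universal cover of $Z^{\mathrm{sm}}$, and let $\lambda(z)=[\Omega(z)]\in\PP(V_\C)$. By the Kodaira--Spencer hypothesis, $\lambda$ is an immersion.

\subsection{The subvariation generated by the holomorphic form}

Let $\mathbf M$ be the generic Mumford--Tate group on $Z$, and let $T'\subset V_\C$ be the $\mathbf M_\C$-submodule generated by $\Omega$. It is independent of the point. It is irreducible because $h^{3,0}=1$. The sum $T'+\overline{T'}$ is generated by the rational plane of an attractor, so it equals $T_\C$ for a rational submodule $T$. This submodule is a subvariation on a finite \'etale cover of $Z^{\mathrm{sm}}$.

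We replace $\mathbf M$ with its image in $\mathrm{GL}(T)$. Let $\fm$ be the Lie algebra of the derived group of $\mathbf M_\C$. Write $\fm=\bigoplus\fm^k$, where $\fm^k$ raises Hodge degrees by $k$. The polarization makes $\overline{T'}$ dual to $T'$ as an $\fm$-module, so $\fm$ acts faithfully on $T'$. We call $Z$ \emph{Hermitian} if $\fm^k=0$ for $|k|\geq2$.

The first part of the next lemma is a form of Lam's theorem \cite{Lam}.

\begin{lemma}\label{lem:dichotomy}
\begin{enumerate}
\item If $Z$ is Hermitian, then $T_t$ has complex multiplication at every attractor $t\in Z^{\mathrm{sm}}$.
\item If $Z$ is not Hermitian, then $\fm$ is simple and $\fm\Omega\not\subset\Fil^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first show that $[\Omega(t)]$ is defined over an imaginary quadratic field. If $T'\neq\overline{T'}$, then $\End_{\mathbf M}(T)$ is such a field. It preserves $A_t$, and $\Omega(t)$ is an eigenvector. If $T'=T_\C$, the orbit of $[\Omega(t)]$ is the unique closed orbit in $\PP(T_\C)$. It is defined over $\Q$, and it is cut out by quadrics by Kostant's theorem. It does not contain the line $\PP(A_{t,\C})$, because $\fm^{-3}=0$. It therefore meets this rational line exactly in $[\Omega]$ and $[\overline\Omega]$, which proves the assertion.

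Each simple factor of $\fm$ moves the line $\C\Omega$. In that factor, $\Fil^0$ is a maximal parabolic subalgebra because the grading has three terms. Hence $\Fil^0\fm$ is the stabilizer of $\C\Omega$. It follows that $\Fil^0\fm$, its conjugate, and the grading element of $\fm$ are defined over the quadratic field. Conjugation negates the grading element, so a nonzero multiple of it is rational. Thus the image of the Deligne torus in $\mathbf M^{\mathrm{ad}}$ lies in a rational torus, and $T_t$ has complex multiplication.

(2) Write $\fm=\fm_1\oplus\fm_2$, where $\fm_1$ is simple and has an element of degree at least two. Suppose that $\fm_2\neq0$. Then $T'=T_1\otimes T_2$, where the $T_i$ are graded, have dimension at least two, and have one-dimensional top pieces. Define the width of a grading as its highest degree minus its lowest degree. The width of $T_1$ is at least two, that of $T_2$ is at least one, and their sum is at most three. Hence the widths are two and one.

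It follows that $T'$ contains $\overline\Omega$. Thus $T'=T_\C$ is symplectic and has a one-dimensional bottom piece. Then $\dim T_2=2$, and $T_1$ is orthogonal. The degree two part of $\mathfrak{so}(T_1)$ is the exterior square of the top line of $T_1$, which is zero. This contradiction shows that $\fm$ is simple.

Let $\mathfrak p$ be the stabilizer of $\C\Omega$. It is a proper parabolic subalgebra containing $\Fil^0\fm$. Suppose that $\fm\Omega\subset\Fil^2$. Then $\fm/\mathfrak p$ is concentrated in degree $-1$. A root vector of degree at least two lies in $\mathfrak p$ together with its opposite, so it belongs to a Levi subalgebra. It acts trivially on $\fm/\mathfrak p$ for degree reasons. This is impossible, since a Levi subalgebra of a proper parabolic in a simple Lie algebra acts faithfully on $\fm/\mathfrak p$.
\end{proof}

\subsection{Algebraic curves in the period image}

We use the following case of the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem~1.1]{BT}. Let $U$ be an irreducible germ of an analytic curve in $Z^{\mathrm{sm}}$, and let $Z'$ be its Zariski closure in $Z$. Let $\fg$ be the complex Lie algebra of the algebraic monodromy group of $Z'$, and let $O'$ be the orbit of $[\Omega]$ under the corresponding connected group. Let $Y\subset O'$ be the Zariski closure of $\lambda(U)$. Then
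\begin{equation}\label{eq:AS}
\dim O'-\dim Z'\leq\dim Y-1 .
\end{equation}
To obtain this, apply their theorem to the product of the smooth locus of $Z'$ with the preimage of $Y$ in the compact dual. The germ $U$ lies in no proper weakly special subvariety of $Z'$, so the intersection containing it has the expected dimension.

We call $Z'$ \emph{homogeneous} if $\dim Z'=\dim O'$. In that case $\lambda$ maps each smooth germ of $Z'$ isomorphically onto a germ of $O'$. Griffiths transversality then gives $\fg\Omega\subset\Fil^2$.

\begin{lemma}\label{lem:exceptional}
Suppose that $Z$ is not Hermitian. There is a proper closed subset $Z_0\subset Z$ containing the singular locus and every homogeneous $Z'$. It is defined over every field of definition of $Z$ that contains $F$.
\end{lemma}

\begin{proof}
Consider pairs $(z,\kappa)$, where $z\in Z^{\mathrm{sm}}$ and $\kappa(s)$ is a polynomial of degree at most three with values in $H_z$. We require that $\kappa(0)$ generate $\Fil^3$ and that $\kappa'(0)\notin\Fil^3$. We also require that the germ of $[\kappa(s)]$ lie in the image under $\lambda$ of the germ of $Z$ at $z$. At each finite order, the last condition is closed and is expressed algebraically by the Gauss--Manin connection. These pairs therefore form a variety. Its image $\Sigma\subset Z$ is constructible and is defined over the same field as $Z$.

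Let $Z'$ be homogeneous. At a smooth point of $Z'$, choose $\xi\in\fg^{-1}$ with $\xi\Omega\neq0$, and let $\kappa(s)=\exp(s\xi)\Omega$. This shows that a dense subset of $Z'$ lies in $\Sigma$.

Conversely, let $z\in\Sigma$. The preimage of $[\kappa(s)]$ is a germ $U$ with $\dim Y=1$. By \eqref{eq:AS}, the point $z$ lies on a homogeneous $Z'$. Suppose that $z$ is Hodge generic in $Z$. Then $\mathbf M$ is also the generic Mumford--Tate group of $T$ on $Z'$. By Andr\'e's theorem \cite{Andre92}, the image of $\fg$ in $\End(T_\C)$ is an ideal of $\fm$. It is nonzero because $\lambda$ is an immersion, so it equals $\fm$. Then $\fm\Omega\subset\Fil^2$, contrary to Lemma~\ref{lem:dichotomy}.

Thus $\Sigma$ contains no Hodge generic point. Being constructible, it is not Zariski dense. Take $Z_0$ to be the union of its closure and the singular locus.
\end{proof}

\subsection{The counting estimate}

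We first compare discriminants with heights. The next lemma is a simple instance of the height bounds of reduction theory; compare \cite{Orr}.

\begin{lemma}\label{lem:height}
Let $q$ range over a fixed Siegel set of positive definite forms on $\R^b$. Let $\varepsilon$ be a $q$-orthogonal projector such that $D\varepsilon$ is integral, where $D\geq1$. Then the entries of $\varepsilon$ are $O(D^b)$.
\end{lemma}

\begin{proof}
Write $q(x)=|anx|^2$. Here $n$ is upper unipotent with bounded entries, and $a$ is diagonal with $0<a_i\ll a_{i+1}$. Let $\varepsilon'=n\varepsilon n^{-1}$. Then
\[
|\varepsilon'_{ij}|\leq a_j/a_i,\qquad a_i^2\varepsilon'_{ij}=a_j^2\varepsilon'_{ji}.
\]
Call $k$ a gap if $a_{k+1}>C'Da_k$, where $C'$ is a large constant. At a gap, the entries $\varepsilon_{ij}$ with $i>k\geq j$ are $O(a_k/a_{k+1})$. They are smaller than $1/D$, so they vanish.

Thus $\varepsilon$ and $\varepsilon'$ are block upper triangular for the partition defined by the gaps. The symmetry above makes $\varepsilon'$ block diagonal. Within a block, $a_j/a_i=O(D^b)$.
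\end{proof}

\begin{proposition}\label{prop:count}
Suppose that $Z$ is not Hermitian. For every $\eta>0$, the number of attractors $t\in Z\setminus Z_0$ with $D(t)\leq x$ is $O_\eta(x^\eta)$.
\end{proposition}

\begin{proof}
By \cite[\S4]{BKT}, we can cover $Z\setminus Z_0$ by finitely many simply connected sets $\mathcal F$ with the following properties. The set $\mathcal F$ and the period map on it are definable in $\R_{\mathrm{an},\exp}$. The Hodge forms at its points lie in finitely many Siegel sets, each taken with respect to a rational basis. Fix one such $\mathcal F$.

For $z\in\mathcal F$, let $\varepsilon(z)\in\End(V_\R)$ be the orthogonal projector onto the real plane underlying $H^{3,0}\oplus H^{0,3}$. A fiber of $\varepsilon$ is defined by the condition that $\Omega(z)$ lie in a fixed plane. A tangent vector $\xi$ to this fiber satisfies
\[
\nabla_\xi\Omega\in(H^{3,0}\oplus H^{0,3})\cap\Fil^2=\Fil^3,
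\]
so $\xi=0$. The fibers are therefore discrete, and by o-minimality their cardinality is bounded.

By Lemma~\ref{lem:height}, an attractor with $D(t)\leq x$ gives a rational point of $\varepsilon(\mathcal F)$ of height $O(x^{b+1})$. By the theorem of Pila and Wilkie \cite{PW}, it suffices to show that $\varepsilon(\mathcal F)$ contains no semialgebraic arc.

Suppose that it contains one. After shrinking the arc, we can parametrize it by an analytic algebraic function $\varepsilon_s$ and lift it to a nonconstant real analytic arc $z(s)$ in $\mathcal F$. The identity $\varepsilon_s\Omega(z(s))=\Omega(z(s))$ extends to complex $s$. Let $U$ be the resulting complex curve germ, and define $Z',O',Y$ as above. Then $Y$ lies in the Zariski closure $Y_1$ of the union of the lines $\PP(\im\varepsilon_s)$. This variety is irreducible and has dimension at most two.

If $\dim Y=1$, then $Z'$ is homogeneous by \eqref{eq:AS}. This is impossible because $z(s)\notin Z_0$. Hence $Y=Y_1$, and \eqref{eq:AS} gives $\dim O'\leq\dim Z'+1$.

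Choose a real $s$ for which $z(s)$ is a smooth point of $Z'$. At this point, $O'$ contains the line through $[\Omega]$ and $[\overline\Omega]$. Thus some $\xi\in\fg^{-3}$ satisfies $\xi\Omega=\overline\Omega$. For $\zeta\in\fg^1$, we have
\[
\zeta\overline\Omega=[\zeta,\xi]\Omega\in\fg^{-2}\Omega .
\]
The space $\fg^1\overline\Omega$ is conjugate to $\fg^{-1}\Omega$, whose dimension is at least $\dim Z'$. Therefore
\[
\dim O'=\sum_{k=1}^3\dim\fg^{-k}\Omega\geq2\dim Z'+1\geq\dim Z'+2 ,
\]
a contradiction.
\end{proof}

\subsection{Proofs of the finiteness theorems}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
By Theorem~\ref{thm:bound}(1), there is an exponent $c'$ with $D(t)\ll d(t)^{c'}$ on $\mathcal A$. Let $Z$ be a component of positive dimension of the Zariski closure of $\mathcal A$. It is defined over a number field $F'\supset F$, and $\mathcal A\cap Z$ is dense in $Z$.

Suppose that $Z$ is not Hermitian, and let $t\in\mathcal A\cap(Z\setminus Z_0)$. Its conjugates over $F'$ are attractors in $Z\setminus Z_0$ with discriminant $D(t)$. There are at least $d(t)/[F':\Q]$ of them. Proposition~\ref{prop:count} gives
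\[
d(t)\ll_\eta D(t)^\eta\ll d(t)^{c'\eta}.
\]
Taking $c'\eta<1$ shows that $d(t)$ is bounded, and hence that $D(t)$ is bounded. By the same proposition, $\mathcal A\cap(Z\setminus Z_0)$ is finite. This contradicts density.

Thus $Z$ is Hermitian. On a finite \'etale cover of $Z^{\mathrm{sm}}$, the period map of $T$ takes values in a connected Shimura variety for $\mathbf M^{\mathrm{ad}}$. It is algebraic by Borel's theorem. By Lemma~\ref{lem:dichotomy}, the closure of its image contains a Zariski dense set of CM points. The Andr\'e--Oort theorem \cite{PST} shows that this closure is a special subvariety. It contains a Hodge generic point, so it is the whole Shimura variety. Hence $Z$ is of Shimura type.

Finally, apply this argument to the set of points of $\mathcal A$ without complex multiplication. By Lemma~\ref{lem:dichotomy}(1), its closure has no component of positive dimension. This set is therefore finite.
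\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:bound}(3), every set of absolute attractors in a logarithmic family satisfies the hypothesis of Theorem~\ref{thm:integral}.
\end{proof}

\section{The five-parameter Hulek--Verrill family}

We give two criteria for an arc to be logarithmic and then treat all degenerations of \eqref{eq:HV}. Let $u$ be the parameter of the arc.

\subsection{Two criteria}

\begin{lemma}\label{lem:nodes}
Suppose that the family along an arc extends to a flat projective family over the disk, and that $\Omega$ generates its relative dualizing sheaf. Assume that the central fiber is singular and has only ordinary double points. Then the arc is logarithmic, and $S$ is not of Shimura type.
\end{lemma}

\begin{proof}
Near the $j$th node, the family has equation $z_1^2+\cdots+z_4^2=u^{k_j}$ with $k_j\geq1$. The period of $\Omega$ over the vanishing cycle $\nu_j$ is $u^{k_j}$ times a unit. By the Picard--Lefschetz formula, the logarithm of monodromy is $N=\pm\sum_jk_j\langle\,\cdot\,,\nu_j\rangle\nu_j$. The real quadratic form $\langle Nx,x\rangle$ is semidefinite, so $\ker N=\bigcap_j\nu_j^\perp$. Hence $N\Omega\neq0$.

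Let $T$ be any subvariation containing $H^{3,0}$, and let $\fm$ be the Lie algebra of its derived generic Mumford--Tate group. Then $N|_T\in\fm$, and
\[
\langle N\Omega,\Omega\rangle=\pm\sum_jk_j\langle\Omega,\nu_j\rangle^2 .
\]
More precisely, let $\gamma$ be any element of the connected algebraic monodromy group, and let $O$ be its orbit through $\Omega$. If $\fm^{-3}=0$, the quadratic form $\langle Nx,x\rangle$ vanishes on $O$. If moreover $\fm^{-2}=0$, then $\langle Nx,\nabla_{\partial_u}\Omega\rangle=0$ for $x=\Omega$, and $N\Omega\in\Fil^2$. In that case $N\Omega$ is a nonzero vector of $\Fil^2$ in the real isotropic subspace $\im N$. For small $u$, the Hodge filtration is close to a filtration of the nilpotent orbit. There $\Fil^2\cap\im N=0$, because $\im N$ is spanned by vanishing cycles of nodes and has type $(1,1)$ in the limit. This property is open and is unchanged by $\exp(\C N)$. We obtain a contradiction, so $\fm^{-2}\oplus\fm^{-3}\neq0$. Thus $S$ is not of Shimura type.
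\end{proof}

\begin{lemma}\label{lem:volume}
Let $\Omega$ be meromorphic at $u=0$, and let $\Vol(u)=\bigl|\int_{X_u}\Omega\wedge\overline\Omega\bigr|$. Suppose that $\Vol(u)\to\infty$ as $u\to0$, and that $\Vol(u)=O_\eta(|u|^{-\eta})$ for every $\eta>0$. Then the arc is logarithmic.
\end{lemma}

\begin{proof}
Otherwise, by regularity of the Gauss--Manin connection, all periods are convergent Puiseux series. For real $u>0$, the volume is then asymptotic to $\kappa u^\alpha$ with $\kappa>0$ and $\alpha\in\Q$. No value of $\alpha$ is compatible with both assumptions.
\end{proof}

\subsection{The family}

Write $a_i=m_i^2$. Let $S\subset\PP^5$ be the open subset on which the $m_i$ and the sums $m_0\pm m_1\pm\cdots\pm m_5$ are nonzero. The fibers are the closures of \eqref{eq:HV} in the permutohedral toric fivefold \cite[\S2.4]{CKM}. They are smooth Calabi--Yau threefolds, and the Kodaira--Spencer map is an isomorphism \cite[Proposition~6.1]{Fu}. If $P_1,P_2$ are the two equations, the holomorphic form is
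\[
\Omega=\operatorname{Res}\frac{\Omega_T}{P_1P_2},
\]
where $\Omega_T$ is the invariant form on the torus. Permuting the $m_i$, changing their signs, or scaling them simultaneously preserves the fibers. These operations change $\Omega$ by a scalar.

Represent a degenerating arc by holomorphic functions $m_i(u)$ that do not all vanish at $u=0$. Let $k$ be the number of indices with $m_i(0)\neq0$.

\subsection{The case \texorpdfstring{$k=6$}{k=6}}

Along a boundary stratum of the toric variety, the initial forms of $P_1$ and $P_2$ involve disjoint sets of variables. The central fiber is therefore smooth there, as in \cite[proof of Lemma~6.6]{Fu}. Its singular points in the torus are the points $X_i=\mu_i$ with $\mu_i=\pm m_i(0)$ and $\sum\mu_i=0$. At least one exists because the arc is degenerating.

Put $X_i=\mu_ie^{y_i}$. The equations become
\[
\sum\mu_i\sinh y_i=0,\qquad\sum\mu_i\cosh y_i=0 .
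\]
The first is smooth. The quadratic term of the second is $\frac12\sum\mu_iy_i^2$, restricted to the hyperplane $\sum\mu_iy_i=0$ modulo $(1,\ldots,1)$. This form is nondegenerate. Thus the singular points are nodes, and Lemma~\ref{lem:nodes} applies.

\subsection{The cases \texorpdfstring{$k=4$ and $k=5$}{k=4 and k=5}}

We use the description as a fiber product \cite{HV}. Order the indices so that each of the triples $(m_0,m_1,m_2)$ and $(m_3,m_4,m_5)$ has at least two entries that are nonzero at $u=0$. Let
\[
s=(X_0+X_1+X_2)\left(\frac{a_0}{X_0}+\frac{a_1}{X_1}+\frac{a_2}{X_2}\right).
\]
Let $E_s$ be the corresponding level curve in $\PP^2$, with its residue differential $\omega_s$. Define $E'_s$ and $\omega'_s$ using the second triple. Eliminating the relative scale of the two triples identifies $X_u$ birationally with the fiber product, and gives $\Omega=\pm ds\wedge\omega_s\wedge\omega'_s$. Up to a constant,
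\[
\Vol(u)=\int_\C\alpha(s)\alpha'(s)\,d^2s,
\]
where $\alpha$ and $\alpha'$ are the areas of the two curves.

Use $r=(X_0+X_1)(a_0/X_0+a_1/X_1)$ as a coordinate on $E_s$. Then $\omega_s=\pm dr/\sqrt{\prod_j(r-r_j)}$, where
\[
r_{1,2}=(m_0\pm m_1)^2,\qquad r_{3,4}=(\sqrt s\pm m_2)^2 .
\]
Write $r_{ij}=r_i-r_j$, and let $s_1,\ldots,s_4$ be the numbers $(m_0\pm m_1\pm m_2)^2$. Then
\begin{equation}\label{eq:products}
r_{12}r_{34}=16m_0m_1m_2\sqrt s,\qquad r_{13}r_{24}\cdot r_{14}r_{23}=\prod_{j=1}^4(s-s_j).
\end{equation}
Let $\rho_+$ and $\rho_-$ be the largest and smallest of $|r_{12}r_{34}|$, $|r_{13}r_{24}|$, and $|r_{14}r_{23}|$. A M\"obius transformation to the Legendre form gives
\begin{equation}\label{eq:area}
\alpha(s)\asymp\frac{1+\log(\rho_+/\rho_-)}{\rho_+}.
\end{equation}
The same formulas hold for $\alpha'$, with points $s'_j$.

For fixed general $s$, both areas stay bounded below as $u\to0$. For a triple with a vanishing entry, $\rho_-\to0$, so its area tends to infinity. Fatou's lemma gives $\Vol(u)\to\infty$.

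For the upper bound, \eqref{eq:products} gives $1/\rho_+\leq\prod_j|s-s_j|^{-1/2}$. If exactly two entries of the triple are nonzero at $u=0$, then the $s_j$ converge in pairs to two distinct points. If all three are nonzero, we use instead $1/\rho_+\ll|s|^{-1/2}$. The second alternative occurs for at most one triple.

For $\eta>0$, equations \eqref{eq:products} and \eqref{eq:area} therefore give, on a fixed large disk,
\[
\alpha(s)\alpha'(s)\ll_\eta|u|^{-\eta}\prod_\sigma|s-\sigma|^{-w_\sigma-\eta}.
\]
Here $\sigma$ runs over the nine centers $0,s_j,s'_j$, and $w_\sigma\in\{0,\frac12\}$. Centers with a common limit have total weight at most $2$. Centers that coincide identically in $u$ have total weight at most $3/2$, because $s_i\neq s'_j$ on $S$.

Distinct centers are at distance at least $2\rho$, where $\rho$ is a fixed power of $|u|$. Outside the disks of radius $\rho$ about the centers, the product above has integral $O(\rho^{-9\eta})$. On such a disk, with total weight $w\leq3/2$ at its center $\sigma$, the product is
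\[
O\bigl(|s-\sigma|^{-w-9\eta}\rho^{\,w-2-9\eta}\bigr).
\]
For small $\eta$, its integral is $O(\rho^{-18\eta})$. Outside the large disk, the integrand is $O(|u|^{-\eta}|s|^{-3})$. Since $\eta$ is arbitrary, Lemma~\ref{lem:volume} applies.

\subsection{The cases \texorpdfstring{$k\leq3$}{k at most 3}}

Here the logarithm need not occur in the leading term of the volume, so we exhibit it in a period. We use the Bessel integrals of \cite{CKM}. For $J\subset\{1,\ldots,5\}$, let
\[
\Phi_J=\int_0^\infty x\,K_0(m_0x)\prod_{j\in J}K_0(m_jx)\prod_{\substack{1\leq j\leq5\\ j\notin J}}I_0(m_jx)\,dx ,
\]
initially for positive $m_i$ with $m_0>m_1+\cdots+m_5$.

\begin{lemma}\label{lem:bessel}
The functions $\Phi_{\{1\}}$ and $\Psi=\sum_{j=2}^5\Phi_{\{1,j\}}$ are complex linear combinations of periods of $\Omega$.
\end{lemma}

\begin{proof}
Let $\theta_i=a_i\partial/\partial a_i$. Every period $\Phi$ satisfies $(1+\sum\theta_i)\Phi=0$, and $a_i^{-1}\theta_i^2\Phi$ is independent of $i$. For the second property, replace $P_1$ with $\sum b_iX_i$. The periods then depend only on the products $a_ib_i$, and
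\[
\partial_{a_i}\partial_{b_i}(P_1P_2)^{-1}=(P_1P_2)^{-2}.
\]
These equations form a Lauricella system $F_C$ in five variables, which has rank $32$ \cite{HT}. By Bessel's equation, the $\Phi_J$ satisfy it.

Monodromy about $a_j=0$ sends $K_0(m_jx)$ to $K_0(m_jx)-\pi\sqrt{-1}\,I_0(m_jx)$. Represent $\Phi_J$ by the monomial $\prod_{j\in J}\ell_j$. Then this monodromy acts as $1-\pi\sqrt{-1}\,\partial_j$, where $\partial_j=\partial/\partial\ell_j$. Since $\Phi_\varnothing\neq0$, the $\Phi_J$ are linearly independent and form a basis of solutions. The span of the periods is thus a space $\mathcal V$ of multilinear polynomials. It is stable under the $\partial_j$ and under permutations of $\ell_1,\ldots,\ell_5$.

The pencil $a=(1:t:\cdots:t)$ has maximally unipotent monodromy at $t=0$ \cite[\S3]{CEvS}, so some period involves $\log^3t$ on that line. Its average over the permutations is a symmetric element of $\mathcal V$ of degree at least three. Applying $\sum\partial_j$ repeatedly shows that $\mathcal V$ contains the elementary symmetric polynomials $\sigma_2$ and $\sigma_3$. Hence it contains
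\[
\sigma_2-\partial_1\sigma_3=\ell_1(\ell_2+\cdots+\ell_5).
\]
Applying $\partial_2$ gives $\ell_1\in\mathcal V$.
\end{proof}

The function $K_0(z)+I_0(z)\log z$ is entire. If $k=1$, we may assume that $m(0)=(1,0,\ldots,0)$. Near this point, $\Phi_{\{1\}}+\Phi_\varnothing\log m_1$ is holomorphic, and $\Phi_\varnothing(m(0))=1$. Hence the arc is logarithmic.

Suppose that $k=2$ or $k=3$. After a permutation, a rotation, and sign changes, we may assume that $m_3(0)=m_4(0)=m_5(0)=0$ and that $m(0)$ lies in the convex region
\[
\operatorname{Re}m_0>0,\qquad\operatorname{Re}m_1>0,\qquad\operatorname{Re}(m_0+m_1)>\sum_{j\geq2}|\operatorname{Re}m_j| .
\]
This region contains the initial domain. The integrands of $\Phi_{\{1\}}$ and $\Psi$ decay exponentially there. Thus both $\Phi_{\{1\}}$ and
\[
\Psi+\Phi_{\{1\}}\log(m_2m_3m_4m_5)
\]
are holomorphic on the region. Since $m_2m_3m_4m_5$ vanishes at $u=0$, it suffices to prove that $\Phi_{\{1\}}(m(0))\neq0$.

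Let $g=2m_0m_1\Phi_{\{1\}}(m_0,m_1,m_2,0,0,0)$ and $\kappa=(m_0^2+m_1^2-m_2^2)/(2m_0m_1)$. When $m_0,m_1,m_2$ are the sides of a triangle and $\kappa=\cos\vartheta$, the classical evaluation of this integral is
\[
g=\int_0^\infty\frac{dy}{1+2\kappa y+y^2}=\frac{\vartheta}{\sin\vartheta}.
\]
Therefore
\[
\frac{\sin\bigl(g\sqrt{1-\kappa^2}\bigr)}{\sqrt{1-\kappa^2}}=1 .
\]
The left side is an entire function of $(g,\kappa)$ that vanishes at $g=0$. The identity holds on the whole slice $m_3=m_4=m_5=0$ of the region by analytic continuation, so $g$ has no zero there.

Every degenerating arc is therefore logarithmic. The case $k=6$ also shows that $S$ is not of Shimura type. With Theorems~\ref{thm:main} and~\ref{thm:bound}, this proves Theorem~\ref{thm:examples} for the Hulek--Verrill family.

\section{Fiber products of elliptic surfaces}

We now treat the second family. Let $\pi:E\to\PP^1$ and $\pi':E'\to\PP^1$ be semistable rational elliptic surfaces with sections, defined over $F$. Let $S\subset\mathrm{PGL}_2$ consist of the elements $g$ that send no critical value of $\pi$ to a critical value of $\pi'$. For $g\in S$, the divisor
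\[
X_g=\{(x,x')\in E\times E':g\pi(x)=\pi'(x')\}
\]
is a Calabi--Yau threefold \cite{Schoen}.

Its normal bundle is the pullback of $T_{\PP^1}$, and the Kodaira--Spencer map is the connecting map on $H^0(\PP^1,T_{\PP^1})$. A vector field on $E$ descends to one on $\PP^1$ that vanishes at the critical values, of which there are at least four. It is therefore vertical. It preserves the zero section, so it is zero. The same holds for $E'$. Hence the Kodaira--Spencer map is injective.

If a degenerating arc has its limit in $\mathrm{PGL}_2$, the central fiber has only nodes, and Lemma~\ref{lem:nodes} applies. Otherwise, the Cartan decomposition gives coordinates on the two lines, depending holomorphically on $u$, in which $g(s)=u^ks$ with $k\geq1$.

Then $\Omega=ds\wedge\omega_s\wedge\omega'_{u^ks}$, where the relative differentials are sections of $\cO(1)$ vanishing at infinity. The area of $E_s$ is comparable to
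\[
\frac1{1+|s|^2}\Bigl(1+\sum_j\bigl|\log\operatorname{dist}(s,s_j)\bigr|\Bigr),
\]
where the $s_j$ are the critical values and the distance is chordal. The same holds for $E'$. Integrating over dyadic annuli gives
\[
\log\frac1{|u|}\ll\Vol(u)\ll\log^3\frac1{|u|}.
\]
Lemma~\ref{lem:volume} applies. This completes the proof of Theorem~\ref{thm:examples}.

\section{Further questions}

\subsection{Other degenerations}
Theorem~\ref{thm:main} does not cover every family. The logarithmic condition fails when an arc has finite monodromy. It also fails when the periods of $\Omega$ over the image of $N$ vanish identically along an arc. We use the condition only to bound $n(t)$. By Theorem~\ref{thm:integral}, a positive answer to the next question would remove it.

\medskip\noindent\textbf{Question.}
In an arbitrary family, can one bound the ramification of the Galois representations at attractors in terms of $d(t)$ and $D(t)$, as Propositions~\ref{prop:rigid} and~\ref{prop:bad} do for logarithmic families?

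\subsection{Absoluteness}
We do not prove that every attractor is absolute. Even its algebraicity, which is the question of Beukers discussed in \cite[\S10.4]{Fu}, is not addressed here. In the other direction, our proof of Theorem~\ref{thm:main} needs a rational Hodge splitting at every conjugate of the parameter.

\medskip\noindent\textbf{Question.}
Does Theorem~\ref{thm:main} hold for Galois attractors of unbounded degree?

\end{document}
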